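\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the affineness of entire Grauert tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Grauert tube is a complex structure near the zero section of the tangent bundle of a compact real analytic Riemannian manifold, determined by the metric. It is called entire when it is defined on the whole tangent bundle. We show that an entire Grauert tube is an affine algebraic manifold, and that its regular functions are the holomorphic functions of exponential growth. The argument proposed by Aguilar and Burns requires the Riemannian volume form to extend holomorphically, which can fail. We cancel the poles of this form by means of the $\partial\bar\partial$-lemma and then construct the embedding directly, without Demailly's criterion.
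\end{abstract}
\maketitle

\section{Introduction}

An \emph{entire Grauert tube} is a connected complex manifold $X$ of dimension $n$ together with a strictly plurisubharmonic exhaustion $\tau\colon X\to[0,\infty)$ of class $C^5$, such that $u=\sqrt\tau$ is plurisubharmonic and
\[
(\partial\bar\partial u)^n=0\quad\text{off } M:=\{\tau=0\}.
\]
Let $\A_k$ be the space of holomorphic functions $f$ on $X$ for which $|f|e^{-ku}$ is bounded, and put $\A=\bigcup_k\A_k$. The basic example is $(\C^*)^n$ with $\tau=\sum(\log|z_j|)^2$, where $\A$ is the ring of Laurent polynomials. Our result is the following.

\begin{thm}\label{main}
Every entire Grauert tube $X$ is biholomorphic to a smooth affine algebraic variety. The variety can be chosen so that its ring of regular functions is $\A$.
\end{thm}

The question goes back to Burns \cite{B}. The first assertion is Theorem~1 of Aguilar and Burns \cite{AB}, whose plan was to extend the Riemannian volume form of $M$ holomorphically to $X$ and to feed it into the affineness criterion of Demailly \cite{D85}. The extension, Proposition~2.1 of \cite{AB}, was questioned in \cite{T}, and Song \cite{S} has given tubes on which it has poles. Burns and Leung \cite{BL} settled the case where $M$ is a Zoll manifold. The closest work to ours is \cite{S}. There the metric is extended meromorphically, and a generalization of Demailly's criterion shows that every point off the polar set has an affine neighborhood whose complement is a hypersurface. We know of no earlier complete proof of the theorem.

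Our proof has three steps. The first recovers one such affine open set $U\subset X$. This is short, because the Ohsawa--Takegoshi theorem bounds a Bergman kernel from below, and when the Bergman space has finite dimension this bound says that a basis gives a proper map. In the second step we compactify $U$. The square of the canonical bundle of $X$ is topologically trivial, so the $\partial\bar\partial$-lemma provides a factor that cancels the poles of the volume form. In the third step we show that finitely many elements of $\A$ give a proper map on all of $X$. Otherwise, Taylor expansion along a sequence tending to infinity defines a divisorial valuation, and a disc transverse to the divisor leads to a contradiction.

Besides the basic description of Grauert tubes and standard function theory and algebraic geometry, we use two $L^2$ theorems, stated in Section~\ref{growth}, and resolution of singularities. No statement of \cite{AB}, \cite{D85} or \cite{S} is assumed, although several ideas come from these papers and are credited where they occur.

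\section{Holomorphic extension of the dual volume form}\label{geom}

We start from the following description of $X$, due to Lempert and Sz\H{o}ke \cite{LS} and to Guillemin and Stenzel \cite{GS}, with real analyticity due to Lempert \cite{L}. The set $M$ is a compact totally real submanifold of dimension $n$, and the K\"ahler form $\omega=\ddb\tau$ induces a real analytic Riemannian metric on it. There is a real analytic identification $X=TM$ under which $u$ is the length of a vector and $\omega$ is the canonical symplectic form. For every geodesic $\gamma$, the map
\[
\C\ni\zeta=x+iy\longmapsto y\dot\gamma(x)\in X
\]
is holomorphic.

Let $SM$ be the unit tangent bundle and $\varphi_x$ its geodesic flow. For $v\in SM$ let $\gamma_v$ be the geodesic with initial velocity $v$, and let $P_v(\zeta)=y\varphi_x(v)$ be the map above. At the point $yv$, $y>0$, the volume form $dV=\omega^n/n!$ is a constant multiple of $y^{n-1}dy\,dv$, where $dv$ is the flow-invariant Liouville measure. Norms $\|\cdot\|$ are pointwise norms for $\omega$. For an $(n,0)$-form $\alpha$ we put $|\alpha|^2=\|\alpha\|^2dV$, a constant multiple of $\alpha\wedge\bar\alpha$. Constants $C$ may change from line to line, and they do not depend on $v$ unless written $C_v$.

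A Jacobi field $\xi$ along $\gamma_v$ comes from a variation of geodesics, hence from a variation of the holomorphic map $P_v$. It therefore defines a vector field $\xi(\zeta)$ along $P_v$ whose $(1,0)$ part is holomorphic. Its horizontal and vertical components are $\xi(x)$ and $y\xi'(x)$. Take an orthonormal basis $e_1,\dots,e_n$ at $\gamma_v(0)$, and define Jacobi fields by
\[
\xi_j(0)=\eta_j'(0)=e_j,\qquad \xi_j'(0)=\eta_j(0)=0.
\]
Since Wronskians are constant,
\begin{equation}\label{sympl}
\omega(\xi_j,\xi_l)=\omega(\eta_j,\eta_l)=0,\qquad \omega(\xi_j,\eta_l)=y\delta_{jl}.
\end{equation}
Let $G(\zeta)$ be the Gram matrix of the $\xi_j(\zeta)$, and put $\Xi=\xi_1^{1,0}\wedge\dots\wedge\xi_n^{1,0}$. We normalize norms so that $\|\Xi\|^2=\det G$.

For $y>0$, and also for $\zeta$ near $0$, the $\xi_j$ span a Lagrangian subspace, so the $\xi_j^{1,0}$ form a complex basis. As in \cite{LS}, write $\eta_l^{1,0}=\sum_jh_{jl}\xi_j^{1,0}$, with a holomorphic matrix $h(\zeta)$. For real $\zeta$ near $0$ we have $h=A^{-1}B$, where $A$ and $B$ are the matrices of the $\xi_j$ and the $\eta_j$ in a parallel orthonormal frame. The Wronskian identities $A^TA'=A'^TA$ and $A^TB'-A'^TB=I$ give
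\begin{equation}\label{hprime}
h'=(A^TA)^{-1}.
\end{equation}
As $h(0)=0$, the matrix $h$ is symmetric. Substituting the definition of $h$ in (\ref{sympl}) gives
\begin{equation}\label{gram}
G=y(\im h)^{-1}\qquad(y>0).
\end{equation}
In particular $\im h$ is positive definite and harmonic. This is the source of the estimates in this section, as it is in \cite{Sz} and \cite{AB}.

\begin{Prop}\label{jacobi}
\textup{(a)} We have $\det G(\zeta)\le C(1+|\zeta|)^{2n}$ on $\C$, and $|\log\det G(iy)|\le C(1+\log y)$ for $y\ge1$.

\textup{(b)} For each $m$, the derivatives of order $m$ of $\varphi_x\colon SM\to SM$ are bounded by a polynomial in $|x|$.
\end{Prop}

\begin{proof}
Harnack's inequality for $\im h$ on the upper half plane, together with (\ref{gram}), gives
\[
\frac{y^2}{|\zeta+i|^2}\,G(i)\le G(\zeta)\le|\zeta+i|^2\,G(i).
\]
By compactness, $G(i)$ and its inverse are uniformly bounded. The lower half plane is covered by $P_v(\zeta)=P_{-v}(-\zeta)$, and (a) follows.

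The same inequalities hold with $(\eta_j,-\xi_j)$ in place of $(\xi_j,\eta_j)$. Thus $\|\xi(x+i)\|\le C(1+|x|)\|\xi(i)\|$ for every Jacobi field $\xi$. If $\xi(i)$ is tangent to $SM$, then $\xi(x+i)=d\varphi_x\,\xi(i)$, so $\|d\varphi_x\|\le C(1+|x|)$. For $m\ge2$, the $m$-th derivative of $\varphi_x$ solves the linearized equation of the flow with an inhomogeneous term. That term is a polynomial with bounded coefficients in the derivatives of lower order. Variation of constants and induction on $m$ give (b).
\end{proof}

The volume form of $M$ need not extend holomorphically, but the square of its dual does. This is the reciprocal of the section $\det g_{\C}$ of \cite{S}, and the formula for its norm is that of \cite[Proposition 4.1]{AB}.

\begin{Prop}\label{section}
There is a holomorphic section $s$ of $K_X^{-2}$ that has no zeros on $M$ and satisfies $\|s\|\le C$ on $X$.
\end{Prop}

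\begin{proof}
On $M$, the expression $(e_1^{1,0}\wedge\dots\wedge e_n^{1,0})^2$ does not depend on the orthonormal basis. It is real analytic, so it extends to a holomorphic section $s_0$ near $M$. Define $s$ on $X\setminus M$ by
\[
s(yv)=\det h'(iy)\;\Xi(iy)^2,\qquad y>0.
\]
This is again independent of the basis, and it is real analytic. By (\ref{hprime}), the holomorphic sections $\det h'\cdot\Xi^2$ and $s_0\circ P_v$ agree for real $\zeta$ near $0$. Hence $s=s_0$ near $M$, and $\bar\partial s=0$ everywhere by real analyticity.

For $c\in\R^n$, the gradient estimate for the positive harmonic function $c^T(\im h)c$ reads $|c^Th'c|\le c^T(\im h)c/y$. Polarize this in a real basis that is orthonormal for $\im h(iy)$. The entries of $h'(iy)$ in that basis are then at most $1/y$ in modulus, so
\[
\|s\|=|\det h'|\det G=\frac{y^n|\det h'|}{\det\im h}\le n!.\qedhere
\]
\end{proof}

\section{Functions of exponential growth}\label{growth}

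We first show that an integral bound on growth implies a pointwise one.

\begin{Prop}\label{PL}
If $\psi$ is plurisubharmonic on $X$, $k\geq0$, and $\int_Xe^{2\psi-2ku}dV<\infty$, then $\psi\le\max_M\psi+ku$.
\end{Prop}

\begin{proof}
By Fubini's theorem and the invariance of $dv$, for almost every $v$ we have
\[
\int_{\C}e^{2\psi(P_v(\zeta))-2k|y|}\,\frac{dx\,dy}{1+x^2}<\infty.
\]
The submean inequality on unit discs gives $\psi\circ P_v\le k|y|+\log(1+|x|)+C_v$. The Phragm\'en--Lindel\"of principle in each half plane improves this to $\psi\circ P_v\le k|y|+\max_M\psi$. So the claim holds almost everywhere, and therefore everywhere by the submean inequality on $X$.
\end{proof}

Applying this with $k+\epsilon$ in place of $k$, and letting $\epsilon\to0$, we get
\begin{equation}\label{BW}
|f|\le e^{ku}\max_M|f|\qquad(f\in\A_k).
\end{equation}
For $F=(f_1,\dots,f_n)$ we write $dF=df_1\wedge\dots\wedge df_n$.

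\begin{Prop}\label{basic}
\textup{(a)} $\dim\A_k\le C(1+k)^n$. Consequently any $n+1$ elements of $\A$ are algebraically dependent.

\textup{(b)} If $f\in\A_k$, the derivatives of order $m$ of $(v,y)\mapsto f(yv)$ on $SM\times[1,\infty)$ are bounded by $C_me^{(k+1)y}$.

\textup{(c)} If $F\in\A^n$, then $\|dF\|\le Ce^{Cu}$.
\end{Prop}

\begin{proof}
(a) This is Siegel's argument. Choose finitely many coordinate balls in $\{u<1\}$ such that the concentric balls of one third the radius cover $M$. If $f\in\A_k$ vanishes to order $m>k$ at all the centers, the Schwarz lemma and (\ref{BW}) give $\max_M|f|\le3^{-m}e^k\max_M|f|$, so $f=0$. This bounds the dimension. The second statement follows by counting monomials.

(b) By (\ref{BW}) and the Paley--Wiener theorem, the bounded function $f\circ\gamma_v$ has Fourier transform supported in $[-k,k]$. Let $Q$ be the inverse Fourier transform of a smooth function that equals $1$ near $[-k,k]$ and has compact support in $(-k-1,k+1)$. Then
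\[
f(yv)=\int_{\R}Q(iy-x)\,f(\gamma_v(x))\,dx,
\]
and $|Q^{(m)}(iy-x)|\le C_{m,N}(1+|x|)^{-N}e^{(k+1)y}$ for all $m$ and $N$. Differentiate under the integral sign, using Proposition~\ref{jacobi}(b).

(c) In local coordinates $t_1,\dots,t_{2n}$ on $SM\times[1,\infty)$, the last of which is $y$, the density of $dV$ is bounded below. Hence
\begin{equation}\label{minors}
\|dF\|^2\le C\sum\big|n\times n\text{ minors of }(\partial f_j/\partial t_l)\big|^2,
\end{equation}
and (b) applies.
\end{proof}

Call a volume form \emph{flat} if it is locally $|\alpha|^2$, with $\alpha$ holomorphic and nowhere zero. We use two $L^2$ theorems on a Stein manifold $W$ of dimension $n$. The first is H\"ormander's estimate, in the form given in \cite{D82}. The second is Ohsawa's version \cite{O} of the Ohsawa--Takegoshi theorem, for extension from a fiber of $F$.

\medskip
\noindent\textbf{(H)} \emph{Let $\nu$ be a flat volume form, $\Phi$ smooth and strictly plurisubharmonic, $\Psi$ plurisubharmonic, and $\beta$ a smooth $\bar\partial$-closed $(0,1)$-form. If the right side below is finite, there is a solution of $\bar\partial w=\beta$ with}
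\[
\int_W|w|^2e^{-\Phi-\Psi}\nu\le\int_W|\beta|^2_{\ddb\Phi}\,e^{-\Phi-\Psi}\nu.
\]

\noindent\textbf{(O)} \emph{Let $F\colon W\to\C^n$ be a local biholomorphism, $\Phi$ plurisubharmonic and finite, and $p\in W$. There is a holomorphic function $f$ that equals $1$ at $p$, vanishes at the other points of $F^{-1}(F(p))$, and satisfies}
\[
\int_W\frac{|f|^2e^{-\Phi}\,|dF|^2}{(1+|F-F(p)|^2)^{n+1}}\le C_ne^{-\Phi(p)}.
\]

Our weight will be $\rho=\sqrt{1+\tau}$, which is smooth and satisfies $u\le\rho\le u+1$. It is strictly plurisubharmonic. Indeed, $\ddb\rho=\omega/2$ along $M$, and off $M$ both $\ddb\rho$ and $\omega$ are combinations of $\ddb u\geq 0$ and $i\partial u\wedge\bar\partial u$ with positive coefficients.

Let $X'$ be the complement in $X$ of an analytic hypersurface, possibly empty. Then $X'$ is Stein. Call a flat volume form $\nu$ on $X'$ \emph{admissible} if $dV\le Ce^{Cu}\nu$. In that case, holomorphic functions on $X'$ that lie in $L^2(e^{-k\rho}\nu)$ are locally square integrable on $X$, so they extend to $X$. By Propositions~\ref{PL} and \ref{basic}(a), \emph{they form a finite dimensional subspace of $\A$}. This remains true if a further hypersurface is removed.

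\begin{Prop}\label{bergman}
Let $\nu$ be admissible on $X'$.

\textup{(a)} For each $p\in X'$ there is $F\in\A^n$ with $dF(p)\ne0$.

\textup{(b)} Let $F\in\A^n$, $\Delta=|dF|^2/\nu$ and $W=\{\Delta\neq0\}\subset X'$. For each $k\geq0$ there is a finite tuple $H$ of elements of $\A$ such that $(F,H)$ is injective on $W$ and
\[
\Delta\,e^{2ku}\le|H|^2\quad\text{on }W.
\]
\end{Prop}

\begin{proof}
(a) Take coordinates $z$ centered at $p$, and a cutoff function $\chi$ equal to $1$ near $p$. For large $k$ the function $\Psi=k\rho+(n+1)\chi\log|z|^2$ is plurisubharmonic. Solve $\bar\partial w_j=\bar\partial(\chi z_j)$ by (H) with $\Phi=\rho$. Then $w_j$ vanishes to second order at $p$, and we take $f_j=\chi z_j-w_j$.

(b) Choose $m$ with $(1+|F|^2)^{n+1}\le Ce^{2m\rho}$. The function $\log\Delta$ is pluriharmonic on $W$. For $p\in W$, apply (O) with $\Phi=2(k+m)\rho+\log\Delta$. Since $1+|F-F(p)|^2\le2(1+|F|^2)(1+|F(p)|^2)$, the resulting function satisfies
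\[
\int_W|f|^2e^{-2(k+2m)\rho}\nu\le\frac{Ce^{-2k\rho(p)}}{\Delta(p)},
\]
with $C$ independent of $p$. Let $H$ be an orthonormal basis of the finite dimensional space of holomorphic functions in $L^2(e^{-2(k+2m)\rho}\nu)$. As $f(p)=1$, the Cauchy--Schwarz inequality gives $\Delta(p)e^{2k\rho(p)}\le C|H(p)|^2$. Moreover $H$ separates $p$ from the other points of its $F$-fiber in $W$, because $f$ does. Multiply $H$ by a constant.
\end{proof}

By Proposition~\ref{section}, the form $\nu_0=\|s\|^{-1}dV$ is admissible on $\{s\ne0\}$. Fix $F_0\in\A^n$ with $dF_0\not\equiv0$, and put
\[
b=s\cdot(dF_0)^2,\qquad U=\{b\ne0\}.
\]
The function $b$ is holomorphic, and $|b|=\|s\|\,\|dF_0\|^2=|dF_0|^2/\nu_0$. Thus $b\in\A$, and Proposition~\ref{bergman}(b) gives tuples $H_k$ in $\A$ with
\begin{equation}\label{bH}
|b|\,e^{2ku}\le|H_k|^2\qquad(k=1,2,\dots).
\end{equation}
Apart from its last clause, the next statement is a case of the main result of \cite{S}.

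\begin{Prop}\label{chart}
The map $E=(1/b,F_0,H_1)$ is a biholomorphism of $U$ onto a smooth affine variety, on which every element of $\A$ is regular.
\end{Prop}

\begin{proof}
The map $E$ is an injective immersion, and it is proper by (\ref{bH}). Its image is therefore a closed submanifold of dimension $n$. The Zariski closure of the image is irreducible, and has dimension $n$ by Proposition~\ref{basic}(a). An irreducible variety is irreducible as an analytic space, so the image equals its closure. For $f\in\A$ the same holds for $(E,f)$. The projection between the two images is a bijective morphism of smooth varieties, hence an isomorphism, so $f$ is regular.
\end{proof}

The theorem now reduces to the following statement, which we prove in Sections~\ref{part1} and \ref{part2}.

\begin{Prop}\label{proper}
There is a finite tuple $H$ of elements of $\A$ with $e^u\le|H|$ on $X$.
\end{Prop}

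\begin{proof}[Proof of Theorem \ref{main}]
The map $(b,F_0,H_1,H)$ is proper, and its fibers are finite because $X$ is Stein. By Remmert's theorem its image $Y$ is an analytic set of dimension $n$. As in the last proof, $Y$ is an affine variety. The map $X\to Y$ is finite, and is biholomorphic over $\{b\ne0\}$, so it is the normalization of the analytic space $Y$. Thus $X$ is biholomorphic to the algebraic normalization of $Y$, which is affine.

Regular functions on $X$ are integral over $\C[b,F_0,H_1,H]$, so they have exponential growth. Conversely, an element of $\A$ is rational by Proposition~\ref{chart} and has no poles, so it is regular.
\end{proof}

\begin{Rem}
The isometries of $M$ and the antiholomorphic involution $v\mapsto-v$ preserve $u$, so they act on $\A$. Hence isometries act algebraically, and $X$ is defined over $\R$ with real locus $M$. In the language of \cite{T}, $X$ is a good complexification of $M$.
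\end{Rem}

\section{Proof of Proposition \ref{proper}: Part 1, a flat volume form}\label{part1}

The form $\nu_0$ is infinite along $\{s=0\}$. We now correct it.

\begin{Prop}\label{flat}
There is a flat volume form $\nu=e^\psi dV$ on all of $X$ with $|\psi|\le C(1+u)$.
\end{Prop}

\begin{proof}
\emph{Construction.} By Hironaka's theorem, $U$ has a smooth projective compactification $\bar U$ whose boundary $D=\bigcup D_j$ is a divisor with simple normal crossings, and on which $E$ extends to a morphism to projective space. Since $X$ retracts onto $M$, where $s$ has no zeros, $K_X^2$ has a continuous section $\kappa$ without zeros. The continuous function $s\kappa$ maps $U$ to $\C^*$. Let $m_j$ be its winding number along a small loop around $D_j$. The exact sequence
\[
H^1(U,\mathbf Z)\longrightarrow H^2(\bar U,U;\mathbf Z)=\bigoplus_j\mathbf Z[D_j]\longrightarrow H^2(\bar U,\mathbf Z)
\]
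shows that $\sum m_jD_j$ is cohomologous to zero. By the $\partial\bar\partial$-lemma, its line bundle has a Hermitian metric of zero curvature. Let $\lambda$ be the logarithm of the norm of the canonical meromorphic section. Then $\lambda$ is pluriharmonic on $U$, and $\lambda-\sum m_j\log|z_j|$ is locally bounded on $\bar U$, where $z_j$ is a local equation of $D_j$. Put
\[
\nu=e^\lambda\nu_0,
\]
a flat volume form on $U$.

\emph{Extension to $X$.} The inclusion $U\to\bar U$ is given by rational functions of $(b,F_0,H_1)$. It therefore extends holomorphically to $X$ outside an analytic set of codimension at least two. Consider a smooth point of $X\setminus U$ outside this set, and let $t$ be a reduced local equation of $X\setminus U$ there. Each $z_j$ pulls back to $t^{k_j}$ times a unit, so $\lambda-(\sum m_jk_j)\log|t|$ is bounded.

A small loop around $\{t=0\}$ is homologous in $U$ to the sum of $k_j$ times the loop around $D_j$. So $\sum m_jk_j$ is the winding number of $s\kappa$ along this loop, which is the order of vanishing of $s$ along $\{t=0\}$. It follows that, in holomorphic coordinates, the logarithm of the density of $\nu$ is bounded near our point. It is pluriharmonic on $U$, so it extends pluriharmonically, first across such points and then across the remaining set of codimension at least two. Thus $\nu$ is a flat volume form on $X$.

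\emph{Growth.} The map $E$ has a pole along every $D_j$ and extends to a morphism, so $|\lambda|\le C\log(2+|E|)$. Since $\psi=\lambda+\log\|dF_0\|^2-\log|b|$, we obtain
\begin{equation}\label{rough}
\psi\le C\big(1+u+\log^+(1/|b|)\big).
\end{equation}
We remove the last term by working along the curves $P_v$. By continuity it suffices to treat the dense set of $v\in SM$ with $b(P_v(0))\ne0$.

Since $\C$ is simply connected, $P_v^*K_X$ has a holomorphic section $\mu$ with $|\mu|^2=\nu$. The entire function $a=\mu(\Xi)$ has no zeros for $y>0$, and
\begin{equation}\label{a}
|a|^2=e^{\psi\circ P_v}\det G.
\end{equation}
By Jensen's inequality, the mean of $\log^+(1/|b\circ P_v|)$ over $|\zeta|=R$ is at most $CR+C_v$. By (\ref{rough}), (\ref{a}) and Proposition~\ref{jacobi}(a), the mean of $\log^+|a|$ has a bound of the same form. Poisson's inequality on the disc of radius $2|\zeta|$ then gives $\log|a(\zeta)|\le k|\zeta|+C_v$, with $k$ independent of $v$.

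On the real axis $|a|\le C|\zeta+i|^n$, because $\psi$ is bounded on $M$. By the Phragm\'en--Lindel\"of principle, the harmonic function
\[
q(\zeta)=\log C+n\log|\zeta+i|+ky-\log|a(\zeta)|
\]
is nonnegative for $y>0$. The values $q(i)$ are bounded uniformly in $v$, by (\ref{a}) and compactness. Harnack's inequality gives $0\le q(iy)\le Cy$ for $y\ge1$, and hence $\big|\log|a(iy)|\big|\le Cy$. Now (\ref{a}) and Proposition~\ref{jacobi}(a) give $|\psi(yv)|\le Cy$.
\end{proof}

\begin{Rem}
The form $\nu$ has the two properties that \cite{AB} sought in the extended Riemannian volume form, namely flatness and a lower bound. One could therefore finish by Demailly's criterion, as planned there. The next section gives a direct argument instead.
\end{Rem}

\section{Proof of Proposition \ref{proper}: Part 2, a valuation at infinity}\label{part2}

From now on $\nu$ is the form of Proposition~\ref{flat}. It is admissible on $X$, and $\int_Xe^{-k\rho}\nu<\infty$ for large $k$. Let $\I$ be the set of $f\in\A$ such that, for every $k$, some finite tuple $H$ in $\A$ satisfies $|f|e^{ku}\le|H|$. We must show that $1\in\I$. Note that $b\in\I$, by (\ref{bH}) and the exponential growth of $b$.

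We need two preliminary facts. The first uses a device from \cite[\S11]{D85}, which also appears in \cite{S}.

\begin{Prop}\label{nozeros}
The elements of $\I$ have no common zero in $X$.
\end{Prop}

\begin{proof}
Given $p\in X$, choose $F\in\A^n$ with $dF(p)\neq0$, and put $\Delta=|dF|^2/\nu$. Apply (O) on $\{\Delta\ne0\}$ with $\Phi=2\log\Delta$. We get $f$ with $f(p)=1$ and $\int|f|^2\Delta^{-1}e^{-Cu}dV<\infty$. Locally on $X$ we can write $\Delta=|\theta|^2$ with $\theta$ holomorphic, and $f/\theta$ extends holomorphically because it is square integrable. So $f$ is holomorphic and $\log(|f|^2/\Delta)$ is plurisubharmonic on $X$. Proposition~\ref{PL} gives $|f|^2\le Ce^{Cu}\Delta$. As $\Delta\le Ce^{Cu}$, we have $f\in\A$, and then $f\in\I$ by Proposition~\ref{bergman}(b).
\end{proof}

The second is a global relative of the strong openness theorem of Guan and Zhou \cite{GZ}. Finite dimensionality makes it easy.

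\begin{Prop}\label{open}
For each nonzero $f\in\A$ there are $c,l>0$ with $\int_X|f|^{-c}e^{-lu}dV<\infty$.
\end{Prop}

\begin{proof}
Fix $k>0$ with $\int e^{-k\rho}\nu<\infty$. Let $\mathcal H$ be the finite dimensional space of holomorphic functions in $L^2(e^{-(k+2)\rho}\nu)$. Let $\mathcal H'\subset\mathcal H$ be the linear subspace of those functions that also lie in $L^2(|f|^{-c}e^{-(k+2)\rho}\nu)$ for some $c>0$. It suffices to show that $1\in\mathcal H'$. Since $\mathcal H'$ is closed, it is enough to approximate $1$ by elements of $\mathcal H'$.

Let $\chi$ be a smooth function on $\R$, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. On $W=\{f\ne0\}$ put $\ell=\epsilon\log|f|$, and apply (H) with
\[
\beta=\bar\partial\big(\chi(\ell)\big),\qquad\Phi=k\rho+\log(1+e^\ell),\qquad\Psi=\ell.
\]
The form $\beta$ is supported where $-2\le\ell\le-1$. On that set $\ddb\Phi\ge C^{-1}i\partial\ell\wedge\bar\partial\ell$, so $|\beta|^2_{\ddb\Phi}\le C$, with $C$ independent of $\epsilon$. Hence the solution $w_\epsilon$ satisfies
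\[
\int_W|w_\epsilon|^2e^{-\Phi-\Psi}\nu\le C\int_{\{|f|\le e^{-1/\epsilon}\}}e^{-k\rho}\nu\longrightarrow0\qquad(\epsilon\to0).
\]
For small $\epsilon$ we have $|f|^\epsilon\le2e^\rho$, and so
\[
e^{-\Phi-\Psi}\ge\tfrac13|f|^{-\epsilon}e^{-(k+1)\rho}\ge\tfrac16e^{-(k+2)\rho}.
\]
Therefore the holomorphic functions $\chi(\ell)-w_\epsilon$ belong to $\mathcal H'$ and converge to $1$ in $\mathcal H$.
\end{proof}

\begin{proof}[End of proof of Proposition \ref{proper}]
Suppose that the proposition is false. The space $\A$ has a countable basis $1=g_1,g_2,\dots$. For each $j$ there is then a point $p_j=y_jv_j$ with
\[
|g_1(p_j)|+\dots+|g_j(p_j)|\le e^{y_j}/j.
\]
Thus $y_j\to\infty$, and every $f\in\A$ satisfies $|f(p_j)|\le e^{y_j}$ for large $j$. By the definition of $\I$,
\begin{equation}\label{small}
|f(p_j)|\le e^{-Ny_j}\quad\text{for large }j,\qquad\text{for each }f\in\I\text{ and each }N.
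\end{equation}
After passing to a subsequence we may assume that $v_j$ converges. Translating a fixed chart of $SM$, and the variable $y$, gives real coordinates $t=(t_1,\dots,t_{2n})$ centered at $p_j$ on a ball of fixed radius.

\emph{Step 1: Taylor series.} We use Robinson's field of asymptotic numbers \cite{R}. Fix a nonprincipal ultrafilter on the indices $j$, and say ``for most $j$'' for a set in it. Take the ring of complex sequences $(a_j)$ such that, for some $N$, $|a_j|\le e^{Ny_j}$ for most $j$. Divide by the ideal of sequences such that, for every $N$, $|a_j|\le e^{-Ny_j}$ for most $j$. A sequence outside the ideal has an inverse modulo the ideal, so the quotient $\mathbf K$ is a field containing $\C$.

By Proposition~\ref{basic}(b), the Taylor coefficients of $f\in\A$ at the points $p_j$ define elements of $\mathbf K$. We obtain a homomorphism of $\C$-algebras
\[
T\colon\A\longrightarrow\mathbf K[[t_1,\dots,t_{2n}]].
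\]
We claim that $T$ is injective, and that the Jacobian matrix of $TF_0$ has rank $n$.

Suppose that $Tf=0$. The exponent in Proposition~\ref{basic}(b) does not depend on the order of the derivative. Taylor's formula therefore shows that, for each $N$,
\begin{equation}\label{ball}
|f|\le e^{-Ny_j}\quad\text{on the ball }|t|\le e^{-y_j},\text{ for most }j.
\end{equation}
This ball has volume at least $C^{-1}e^{-2ny_j}$. If $f\ne0$, the integral of Proposition~\ref{open} is thus at least $C^{-1}e^{(cN-l-2n)y_j}$ for infinitely many $j$, which is absurd for large $N$. So $T$ is injective.

If all $n\times n$ minors of the Jacobian matrix of $TF_0$ vanished, the same use of Taylor's formula would give (\ref{ball}) for the minors of $\partial F_0/\partial t$. By (\ref{minors}) and $|b|\le C\|dF_0\|^2$, it would give (\ref{ball}) for $b$. We have just seen that this is impossible, and the claim is proved.

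\emph{Step 2: a divisorial valuation.} Let $\mathcal K$ be the fraction field of $\A$. By Proposition~\ref{chart} it is the function field of $U$. The map $T$ embeds $\mathcal K$ in the fraction field of $\mathbf K[[t]]$, and the order of vanishing at $t=0$ restricts to a discrete valuation $\val$ of $\mathcal K$, trivial on $\C$. We have $\val\ge0$ on $\A$, and $\val>0$ on $\I$ by (\ref{small}). In particular $\val$ is nontrivial, so the transcendence degree $r$ of its residue field is at most $n-1$. We show that $r=n-1$.

Let $\mathcal F$ be the completion of the fraction field of $\mathbf K[[t]]$. The derivations $\partial/\partial t_l$ lower the order by at most one, so they extend to a continuous gradient $\nabla\colon\mathcal F\to\mathcal F^{2n}$. By Cohen's structure theorem, the closure of $\mathcal K$ in $\mathcal F$ is a Laurent series field $\Bbbk((\varpi))$, where the subfield $\Bbbk$ is algebraic over some $\C(a_1,\dots,a_r)$. The $\mathcal F$-span of $\nabla a_1,\dots,\nabla a_r,\nabla\varpi$ is closed and contains the gradient of every element of $\Bbbk[\varpi,\varpi^{-1}]$. It therefore contains the gradient of every element of $\mathcal K$. By Step~1 these gradients span a space of dimension at least $n$, so $n\le r+1$.

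Following Zariski, adjoin to $\C[b,F_0,H_1]$ a set of $n-1$ elements of the valuation ring whose residues are algebraically independent, and normalize. The result is the coordinate ring of a normal affine variety $Y'$ with function field $\mathcal K$, and it lies in the valuation ring. The center of $\val$ on $Y'$ is a proper subvariety of dimension at least $n-1$, hence a prime divisor $\Sigma$. So $\val$ is a positive multiple of the order of vanishing along $\Sigma$.

\emph{Step 3: a disc.} Choose a point of $\Sigma$ near which $Y'$ is smooth and $\{b=0\}=\Sigma$. Take a small holomorphic disc in $Y'$, with coordinate $z$, that meets $\Sigma$ only at this point, $z=0$. The map $(1/b,F_0,H_1)$ carries the punctured disc into $U$. Call the resulting map to $X$ $\delta$.

By Proposition~\ref{chart}, a function $f\in\A$ can have poles on $Y'$ only along $\{b=0\}$. Since $\val f\ge0$, the function $f\circ\delta$ extends holomorphically across $z=0$. If $f\in\I$, it vanishes there. Let $m$ be the order of the zero of $b\circ\delta$. By (\ref{bH}), for every $k$,
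\[
u(\delta(z))\le\frac m{2k}\log\frac1{|z|}+C_k\qquad\text{near }z=0.
\]
The function $u\circ\delta$ is subharmonic on the punctured disc, so by the maximum principle it is bounded near $0$. As $u$ is an exhaustion, $\delta(z)$ has a limit point $p\in X$ as $z\to0$. Every element of $\I$ vanishes at $p$, contrary to Proposition~\ref{nozeros}.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Open questions}

Section~\ref{part2} argues by contradiction, and gives no value of $k$ for which $\A_k$ generates $\A$. It would be interesting to bound such a $k$ in terms of the Riemannian geometry of $M$.

The algebraicity conjecture of \cite{B} concerns more general Monge--Amp\`ere exhaustions. The center $M$ entered our proof through the compact family of entire curves $P_v$ and through the topological triviality of $K_X^2$. We do not know what should replace these in general.

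\end{document}
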